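\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FV}{FV}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Sol}{Sol}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Polynomial and exponential filling functions of polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the largest $k$ for which the filling function $\FV^{k+1}$ of a polycyclic group is not polynomially bounded. For abelian-by-nilpotent polycyclic groups we find all such $k$, and we show that every finite set of dimensions occurs.
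\end{abstract}
\maketitle

The Dehn function of a polycyclic group is either polynomially bounded or exponential, and Cornulier and Tessera \cite{CT} gave an algebraic test that separates the two cases. The corresponding problem for the functions $\FV^{k+1}$, which measure the volume needed to fill $k$-cycles, goes back to Gromov's study of solvable groups \cite[Ch.~5]{GroAII}. Several families are understood. Nilpotent groups satisfy polynomial inequalities in all dimensions \cite{GroAII,Pallier}. In $\Sol_{2r+1}=\R^{r+1}\rtimes\R^r$, cycles of dimension less than $r$ satisfy Euclidean inequalities \cite{YoungSol}, while some $r$-cycles need exponentially large fillings; such cycles underlie the lower bounds for arithmetic groups in \cite{ECHLPT,LY}. A group can also have several bad dimensions, since Young \cite{Young} showed that a product of loops which are hard to fill is hard to fill.

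In this note we find the last bad dimension of every polycyclic group, and all the bad dimensions of every abelian-by-nilpotent (in particular, metabelian) one. Let $r$ be the least integer such that a finite-index subgroup of a polycyclic group $\Gamma$ maps onto $\Z^r$ with nilpotent kernel. We show that $\FV_\Gamma^{k+1}$ is polynomially bounded for $k>r$ and grows at least like $\exp(n^\epsilon)$ for $k=r\ge1$. Thus $r$ is a quasi-isometry invariant. If $\Gamma$ is abelian-by-nilpotent, we show that $\FV_\Gamma^{k+1}$ fails to be polynomially bounded exactly when some set of weights positively spans a $k$-dimensional subspace. For $\Gamma=\Z^d\rtimes\Z^q$ it is then equivalent to $\exp(n^{1/k})$. For general polycyclic groups and $k<r$, we prove only one direction of this criterion.

The method comes from \cite{Young}. There, a filling of a product of loops is projected to each factor. If all the projections of its support are small, each carries a cohomology class, and the cup product of these classes shows that the torus cannot bound. We apply this argument in groups that are not products, replacing the product of loops by a cycle built from a common multiple in a nilpotent group ring. For the upper bound we run the argument backwards: the projections of a cycle span a complex of polynomial complexity, whose homology we compute factor by factor.

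We first fix notation. Suppose that $\Gamma$ acts freely and cocompactly on a contractible CW-complex $X$. Write $\|\cdot\|$ for the $\ell^1$-norm of an integral chain. For $k\ge1$, let
$$\FV_\Gamma^{k+1}(n)=\sup_{\substack{z\in Z_k(X)\\ \|z\|\le n}}\ \min\{\|\beta\| \mid \beta\in C_{k+1}(X),\ \partial\beta=z\}.$$
We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\sim g$ if $f\preceq g\preceq f$. Up to $\sim$, the function $\FV_\Gamma^{k+1}$ is a quasi-isometry invariant (see the proof of \cite[Lemma~1]{Young}). For $k\ge3$ it is equivalent to the higher-order Dehn function $\delta^k_\Gamma$ (see \cite{ABDY}). Throughout, $C$ denotes a constant which depends only on the group, on $k$ and on choices fixed once and for all. Its value may change from line to line.

Every polycyclic group has a finite-index subgroup which is a cocompact lattice in a simply connected solvable Lie group \cite[Ch.~III, IV]{Rag}. So let $\Gamma$ be a lattice in such a group $G$. Give $G$ a left-invariant Riemannian metric, and let $X$ be the lift of a smooth triangulation of $\Gamma\backslash G$.

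For a set $S$, let $D_j(S)$ be the free abelian group on the $(j+1)$-tuples in $S$, with the simplicial boundary map. Any map $f:S\to S$ is chain homotopic to the identity by the \emph{prism operator}
$$(x_0,\dots,x_j)\mapsto\sum_l(-1)^l(x_0,\dots,x_l,f(x_l),\dots,f(x_j)).$$
A chain in $D_*(G)$ has \emph{scale} $s$ if all its tuples have diameter at most $s$. We order the vertices of $X$, so that $C_*(X)\subset D_*(G)$. The following facts are standard.

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item For every $s$ there are $s'$ and $C$ such that each $k$-cycle $z\in D_k(G)$ of scale $s$ bounds a chain of scale $s'$ and norm at most $C\,\FV_\Gamma^{k+1}(C\|z\|)+C\|z\|$.
\item If a cellular cycle bounds a compactly supported integral current of mass $M$, then it bounds a cellular chain of norm at most $CM$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many orbits of cellular cycles of bounded norm and diameter. By induction on degree, we obtain a chain map, in degrees at most $k$, which sends each tuple of diameter at most $s$ to a nearby cellular chain of bounded norm. Coning gives a homotopy of bounded norm and scale from this map to the identity in $D_*(G)$. This proves (1). Part (2) is the deformation theorem \cite{FF}, \cite[Ch.~10]{ECHLPT}.
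\end{proof}

By Lie's theorem, a real representation $V$ of a connected solvable Lie group becomes triangular after complexification. The logarithms of the absolute values of the diagonal entries are homomorphisms to $\R$, called the \emph{weights} of $V$. We identify them with their derivatives. If they all equal $\chi$, we say that $V$ is \emph{pure} of weight $\chi$. In that case
\begin{equation}\label{eq:pure}
|gv|\le C(1+d(1,g))^Ce^{\chi(g)}|v|\qquad(v\in V),
\end{equation}
because a product of $j$ bounded triangular matrices whose diagonal entries have modulus one has norm at most polynomial in $j$. Every representation of a connected nilpotent Lie group is a direct sum of pure ones.

\begin{dfn}[Critical dimensions]
Let $U$ be a connected nilpotent normal subgroup of $G$ such that $G/U$ is nilpotent, and let $\fu\subset\fg$ be the Lie algebras. An integer $k\ge1$ is \emph{critical} for $(G,U)$ if there are weights $\chi_1,\dots,\chi_m$ of $\fu/[\fu,\fu]$ whose nonnegative linear combinations form a $k$-dimensional linear subspace of $\fg^*$.
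\end{dfn}

In a commutative group ring, the product $\prod_i(1-x_i)$ is a multiple of each of its factors. We need a substitute for this element in a nilpotent group. The proof below is the usual Artin--Rees argument from the theory of localization \cite{Smith}.

\begin{lemma}\label{lem:ore}
Let $\Lambda$ be a free nilpotent group on $x_1,\dots,x_m$. There is an element $\alpha=\sum\alpha_\gamma\gamma\in\Z\Lambda$ whose image under the abelianization map $\Z\Lambda\to\Z[\Z^m]$ is nonzero, and whose coefficients sum to zero on every coset $\gamma\langle x_i\rangle$, for every $i$.
\end{lemma}
\begin{proof}
Call a left $\Z\Lambda$-module \emph{torsion} if each of its elements is killed by an element with nonzero image in $\Z[\Z^m]$. Quotients of torsion modules are torsion, and so are extensions, since $\Z[\Z^m]$ is a domain.

Let $M$ be a finitely generated module. Suppose that the action of $\zeta\in[\Lambda,\Lambda]$ on $M$ commutes with that of $\Lambda$, and put $\nu=1-\zeta$. We claim that $M$ is torsion if $M/\nu M$ is. Each $\nu^jM/\nu^{j+1}M$ is a quotient of $M/\nu M$, so each $M/\nu^jM$ is torsion. Let $x\in M$. The submodules $M_j=\{y\mid \nu^jy\in\Z\Lambda x\}$ increase, and $\Z\Lambda$ is Noetherian \cite{Hall}, so $M_{j-1}=M_j$ for some $j$. Choose $\lambda$ with nonzero image in $\Z[\Z^m]$ and $y\in M$ such that $\lambda x=\nu^jy$. Then $\nu^{j-1}y=\mu x$ for some $\mu\in\Z\Lambda$, so $(\lambda-\nu\mu)x=0$. Since $\nu$ maps to zero in $\Z[\Z^m]$, the claim follows.

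Apply the claim along a central series of $\Lambda$ with cyclic factors which passes through $[\Lambda,\Lambda]$. It shows that $M$ is torsion whenever its module of $[\Lambda,\Lambda]$-coinvariants is. For $M=\bigoplus_i\Z[\Lambda/\langle x_i\rangle]$, the coinvariants are killed by $\prod_i(1-x_i)$. Hence $M$ is torsion, and we take $\alpha$ to kill the element $(\langle x_1\rangle,\dots,\langle x_m\rangle)$.
\end{proof}

We can now prove the lower bound.

\begin{thm}\label{thm:lower}
If $k$ is critical for $(G,U)$, then there is an $\epsilon>0$ such that
$$\FV_\Gamma^{k+1}(n)\succeq\exp(n^\epsilon).$$
If $G=U\rtimes\R^q$, one can take $\epsilon=1/k$.
\end{thm}
\begin{proof}
Let $\chi_1,\dots,\chi_m$ be distinct nonzero weights which positively span a $k$-dimensional subspace $W$. Let $h:G\to W^*$ be the homomorphism given by $h(g)(\chi)=\chi(g)$. Choose a nilpotent subalgebra $\fc$ with $\fc+\fu=\fg$. A Cartan subalgebra will do, and if $G=U\rtimes\R^q$ we take $\fc=\R^q$. The weights vanish on $\fu$, so they are determined by their restrictions to $\fc$.

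We begin with the maps that replace the projections to factors. Let $V_i$ be the pure summand of weight $\chi_i$ in the $G/U$-module $\fu/[\fu,\fu]$, and let $\pi_i:\fu\to V_i$ be the equivariant projection. Since $\fc$ acts nilpotently on $\fc\cap\fu$, we have $\pi_i(\fc\cap\fu)=0$. We may therefore send $a+u$, for $a\in\fc$ and $u\in\fu$, to the affine map $v\mapsto av+\pi_i(u)$. This is a homomorphism from $\fg$ to the affine Lie algebra of $V_i$, and it integrates to an affine action of $G$. The orbit map $c_i:G\to V_i$ of the origin satisfies
$$c_i(gg')=c_i(g)+gc_i(g'),\qquad c_i(\exp(u)\exp(a))=\pi_i(u).$$
Decompose $\fu$ into pure summands under $\fc$, and choose $v_i$ in the summand of weight $\chi_i$ with $\pi_i(v_i)\ne0$. Then $\pi_j(v_i)=0$ for $j\ne i$. Let $p_i:G\to\R$ be the composition of $c_i$ with a linear form taking the value $1$ on $\pi_i(v_i)$. By \eqref{eq:pure}, if $g$ and $g'$ are a bounded distance apart, then
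\begin{equation}\label{eq:step}
|p_i(g)-p_i(g')|\le C(1+d(1,g))^Ce^{\chi_i(g)}.
\end{equation}

Next we construct the cycle. Fix a subspace $B\subset\fc$ which the derivative of $h$ maps isomorphically onto $W^*$. Let $R$ be a large integer, let $t=e^R$, and let
$$P=\{a\in B\mid \chi_i(a)\le2R\text{ for all }i\}.$$
Since the $\chi_i$ positively span $W$, this is a compact $k$-dimensional polytope of diameter at most $CR$. As $\fc$ is nilpotent, $\exp:P\to G$ is $CR^C$-Lipschitz. We can thus triangulate $P$ with at most $CR^{1/\epsilon}$ simplices whose images under $\exp$ have bounded diameter, where $\epsilon>0$ is fixed. If $\fc$ is abelian, $\exp$ is uniformly Lipschitz and $CR^k$ simplices suffice.

Let $\Lambda$ be free nilpotent on $x_1,\dots,x_m$, of the same class as $U$, and let $\alpha$ be as in Lemma~\ref{lem:ore}. Let $\gamma\mapsto\gamma_t$ be the homomorphism $\Lambda\to U$ which sends $x_i$ to $\exp(tv_i)$. If $a\in B$ satisfies $|a|\le CR$ and $\chi_i(a)=2R$, then \eqref{eq:pure} gives
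\begin{equation}\label{eq:small}
d\bigl(1,\exp(-a)\exp(tv_i)\exp(a)\bigr)\le CR^Ce^{-R}\le1.
\end{equation}
In particular, $d(1,\gamma_t)\le CR$ for $\gamma\in\supp\alpha$.

For each $J\subset\{1,\dots,m\}$, fix a representative $\gamma^J$ of each coset $\gamma\langle x_i\mid i\in J\rangle$. For $a\in P$ put $J(a)=\{i\mid\chi_i(a)=2R\}$ and
$$g_\gamma(a)=(\gamma^{J(a)})_t\exp(a).$$
Let $[P]\in D_k(B)$ be the fundamental chain of the triangulation, formed using a total order on the vertices, and define
$$z=\sum_\gamma\alpha_\gamma\,(g_\gamma)_*[P]\in D_k(G).$$
For $\gamma\in\supp\alpha$, the element $\gamma^{-1}\gamma^{J(a)}$ is a word of bounded length in the $x_i$ with $i\in J(a)$. By \eqref{eq:small}, $g_\gamma(a)$ is within bounded distance of $\gamma_t\exp(a)$. Hence the scale of $z$ is bounded independently of $R$, and its vertices lie within $CR$ of the identity. Each simplex of $\partial P$ lies in some hyperplane $\chi_i=2R$, and its image under $g_\gamma$ then depends only on the coset $\gamma\langle x_i\rangle$. By the choice of $\alpha$, these images cancel. Thus $z$ is a cycle, and $\|z\|\le CR^{1/\epsilon}$.

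Let $\beta$ be a filling of $z$ given by Lemma~\ref{lem:standard}(1). After discarding the connected components of $\beta$ that miss $z$, we may assume that its vertices lie within $C(R+\|\beta\|)$ of the identity. Call a tuple \emph{central} if the convex hull of its image under $h$ meets the unit ball of $W^*$. The $\chi_i$ are bounded on the central tuples of $\beta$, so by \eqref{eq:step}, each $p_i$ varies on such a tuple by at most
$$L=C(R+\|\beta\|)^C.$$

Choose $(b_1,\dots,b_m)\in\Z^m$ whose coefficient in the image of $\alpha$ is nonzero. By a \emph{gap} of $p_i$ we mean an open interval of length greater than $L$ which contains no value of $p_i$ at a vertex of $\beta$. We claim that for some $i$, one of the two intervals
$$[t(b_i-1),tb_i],\qquad[tb_i,t(b_i+1)]$$
contains no gap of $p_i$.

Suppose not, and choose a gap in each interval. Let $f_i(g)=1$ if $p_i(g)$ lies between the two chosen gaps of $p_i$, and let $f_i(g)=0$ otherwise. Let $\omega$ be a $k$-form on $W^*$ with integral $1$ and support in the unit ball. Consider the cup product $\Omega=f_1\cup\dots\cup f_m\cup h^*\omega$, that is, the cochain
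$$\Omega(g_0,\dots,g_k)=f_1(g_0)\cdots f_m(g_0)\int_{[h(g_0),\dots,h(g_k)]}\omega,$$
where the integral is over an affine simplex. Let $\tau$ be a tuple of $\beta$. If $\tau$ is not central, $\Omega$ vanishes on its faces. If it is central, each $f_i$ is constant on it, and $\Omega(\partial\tau)=0$ by Stokes' theorem. So $\Omega(z)=\Omega(\partial\beta)=0$.

On the other hand, $h(g_\gamma(a))=h(\exp a)$. For large $R$, the central tuples of $z$ therefore come from simplices disjoint from $\partial P$. At their vertices $g_\gamma(a)=\gamma_t\exp(a)$, and $p_i$ equals $t$ times the exponent sum of $x_i$ in $\gamma$. Thus $f_1\cdots f_m$ is $1$ there if $\gamma$ maps to $(b_1,\dots,b_m)$, and $0$ otherwise. Up to sign, $\Omega(z)$ is then the coefficient of $(b_1,\dots,b_m)$ in the image of $\alpha$. This is nonzero, which proves the claim.

Since $\beta$ has at most $(k+2)\|\beta\|$ vertices, the claim gives
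$$e^R\le\bigl((k+2)\|\beta\|+1\bigr)L.$$
Hence $\|\beta\|\ge e^{R/C}$ for large $R$. By Lemma~\ref{lem:standard}(1), $\FV_\Gamma^{k+1}(CR^{1/\epsilon})\ge e^{R/C}$, and the theorem follows.
\end{proof}

If $U$ is abelian, we can take $\alpha=\prod_i(1-x_i)$, and $z$ consists of $2^m$ copies of $P$ glued along facets. When $G=(\Sol_3)^k$, the polytope is a cube and $z$ is the torus used in \cite{Young}. When $P$ is a simplex, $z$ is an octahedral sphere, as in \cite{ECHLPT} and in \AA berg's work on finiteness properties \cite{Aberg}.

We now prove the converse for abelian $U$.

\begin{thm}\label{thm:upper}
Let $G=\R^d\rtimes N$, where $N$ is a simply connected nilpotent Lie group. Then $\FV_\Gamma^{k+1}(n)\preceq\exp(n^{1/k})$ for all $k\ge1$. If $k$ is not critical for $(G,\R^d)$, then $\FV_\Gamma^{k+1}$ is polynomially bounded.
\end{thm}
\begin{proof}
Write $\R^d=U_1\oplus\dots\oplus U_m$, where $U_i$ is pure of weight $\chi_i$; one of the weights may be zero. Identify $G$ with the vector space $\R^d\times\fn$ by $(u,a)\mapsto u\exp(a)$. Convex hulls, straight simplices and linear homotopies refer to these coordinates. By \eqref{eq:pure} and the nilpotency of $\fn$, the length of a tangent vector $(\dot u,\dot a)$ at $(u,a)$ agrees, up to a factor $C(1+|a|)^C$, with
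\begin{equation}\label{eq:metric}
|\dot a|+\sum_ie^{-\chi_i(a)}|\dot u_i|.
\end{equation}
For $L\ge1$, call a subset of $G$ \emph{$L$-thin} if any three of its points $(u,a)$, $(u',a')$, $(u'',a'')$ satisfy
$$|a|\le L\quad\text{and}\quad|u_i-u_i'|\le Le^{\chi_i(a'')}\text{ for all }i.$$
The convex hull of an $L$-thin set is $L$-thin. By \eqref{eq:metric}, the difference of two points of the hull has length at most $CL^C$ as a tangent vector at any point of the hull. In particular, a straight simplex of dimension at most $k+1$ with $L$-thin vertex set is $CL^C$-Lipschitz.

Let $z$ be a cellular $k$-cycle with $\|z\|\le n$, and let $Z$ be its vertex set. It has at most $n$ components, and a factor of $n$ affects neither bound. So we may assume that $\supp z$ is connected and, after translating, that it lies within $Cn$ of the identity. A point $(u,a)$ within distance $R\ge1$ of the identity satisfies
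$$|a|\le CR^C,\qquad|\chi_i(a)|\le CR,\qquad|u|\le e^{CR}.$$
If $g=(u,a)$ and $g'=(u',a')$, the first coordinate of $g^{-1}g'$ is $\exp(-a)(u'-u)$. Together with \eqref{eq:pure}, this shows that a subset $Y\subset\supp z$ of diameter at most $R$ is $L_R$-thin, where
$$L_R=Cn^Ce^{CR}.$$
Moreover, each $\chi_i$ varies by at most $CR$ on the hull of $Y$, so the norms \eqref{eq:metric} at different points of the hull agree up to a factor $e^{CR}$. Consequently,
\begin{equation}\label{eq:homotopy}
\parbox{0.8\textwidth}{the linear homotopy between two $CL_R^C$-Lipschitz maps from a simplex to the hull of $Y$ is $CL_R^C$-Lipschitz.}
\end{equation}

For the first assertion we use Gromov's filling theorem: an integral $k$-cycle of mass $M$ in an $\ell^\infty$-space bounds an integral current of mass at most $CM^{(k+1)/k}$ which is supported within $CM^{1/k}$ of the cycle, where $C$ depends only on $k$ (see \cite[\S4]{GroFRM}, and \cite{Wen05,Wen11} for currents). Embed $\supp z$ isometrically in an $\ell^\infty$-space. We obtain a filling of mass at most $Cn^2$ in the $R$-neighborhood of $Z$, where $R=Cn^{1/k}$. On this neighborhood define
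$$\Phi(y)=\frac{\sum_{g\in Z}w_g(y)\,g}{\sum_{g\in Z}w_g(y)}\in\R^d\times\fn,\qquad w_g(y)=\max\{0,2R-d(y,g)\}.$$
The denominator is at least $R$. If $d(y,y')\le R$, the vertices which contribute to $\Phi(y)$ or $\Phi(y')$ form a set of diameter at most $5R$. By thinness, $d(\Phi(y),\Phi(y'))\le CL_R^Cd(y,y')$. The same inequality holds for distant points, since the image of $\Phi$ has diameter at most $CL_R^C$. Push the filling forward by $\Phi$, and join $\Phi_*z$ to $z$ using \eqref{eq:homotopy}. The result has mass at most $CL_R^C\le\exp(Cn^{1/k})$, and Lemma~\ref{lem:standard}(2) applies.

Now suppose that $k$ is not critical. By \eqref{eq:homotopy}, $z$ is homologous to its straightening by a chain of mass at most $Cn^C$. It therefore suffices to find a chain in $D_{k+1}(G)$ with boundary $z$ and norm at most $Cn^C$, all of whose tuples are $Cn^C$-thin.

Let $E_i\subset U_i$ be the projection of $Z$, and let $E=\prod_iE_i\subset\R^d$. Then $|E|\le Cn^m$. Choose $1\le M\le Cn^C$ so that the simplices of $z$ are $M$-thin. Choose $T\le Cn$ so that $|\chi_i|\le T$ on $Z$ and each $E_i$ has diameter at most $e^T$. For $t\ge-T$, let $\approx_t$ be the equivalence relation on $E_i$ generated by the pairs at distance at most $Me^t$. For $t<-T$, let it be equality. Its classes have diameter at most $|Z|Me^t$. For a tuple $\sigma=(a_0,\dots,a_j)$ in $\fn$ and $u,u'\in E$, write $u\approx_\sigma u'$ if
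$$u_i\approx_{t_i}u_i'\text{ for all }i,\qquad\text{where }t_i=\min_l\chi_i(a_l).$$
This relation becomes coarser when we pass to a face of $\sigma$.

Let $\cA\subset D_*(G)$ be the subcomplex spanned by the tuples $((u^0,a_0),\dots,(u^j,a_j))$ in $E\times\fn$ for which the $u^l$ lie in a single $\approx_\sigma$-class $\xi$, where $\sigma=(a_0,\dots,a_j)$. Then $z\in\cA$. A tuple of $\cA$ is $Cn^C$-thin provided that its $\fn$-coordinates have norm at most $Cn^C$. Let $\cB$ be the chain complex whose basis is the set of pairs $(\sigma,\xi)$, with $\xi$ a $\approx_\sigma$-class. A face of $(\sigma,\xi)$ consists of a face of $\sigma$ and the class containing $\xi$. There is a natural chain map $\phi:\cA\to\cB$.

We claim that it is enough to fill $\phi(z)$ in $\cB$. Let $K(\sigma,\xi)\subset\cA$ be spanned by the tuples whose $\fn$-part $\tau$ uses only entries of $\sigma$ and whose $E$-coordinates lie in the $\approx_\tau$-class containing $\xi$. This is a subcomplex. It contains the corresponding subcomplex for each face of $(\sigma,\xi)$, and it contains every tuple that $\phi$ sends to $(\sigma,\xi)$. Fix $u\in\xi$. The prism operator of the map $(u',a)\mapsto(u,a)$ preserves $K(\sigma,\xi)$, and the image of this map can be coned off to $(u,a_0)$ within $K(\sigma,\xi)$. So every reduced $j$-cycle $c$ in $K(\sigma,\xi)$ bounds a chain of norm at most $(j+2)\|c\|$ there. The acyclic carrier construction now gives a chain map $\psi:\cB\to\cA$ and a chain homotopy from $\psi\phi$ to the identity. In degrees at most $k+1$ their norms are bounded in terms of $k$, and they introduce no new points of $\fn$. Thus we need only fill $\phi(z)$ by a chain of norm at most $Cn^C$, using points of $\fn$ of norm at most $Cn^C$.

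To do this, we split $\cB$ using the standard basis of zero-dimensional persistent homology \cite{EH}. Order each $E_i$. If $x\in E_i$ is not the first element, let $\theta(x)\in[-T,T]$ be the least $t$ such that $x\approx_tx^-$ for some earlier element $x^-$. Choose such an $x^-$ and put $e_x=x-x^-$. If $x$ is first, put $\theta(x)=\infty$ and $e_x=x$. The $e_x$ form a basis of $\Z[E_i]$, and each point of $E_i$ is a sum of at most $|E_i|$ of them. Those with $\theta(x)\le t$ lie in the kernel of $\Z[E_i]\to\Z[E_i/{\approx_t}]$. They span it, because modulo these elements every point equals the first point of its class.

For $x=(x_1,\dots,x_m)\in E$, put
$$e_x=e_{x_1}\otimes\dots\otimes e_{x_m},\qquad H_i(x)=\{a\in\fn\mid\chi_i(a)\ge\theta(x_i)\}.$$
The kernel of $\Z[E]\to\Z[E/{\approx_\sigma}]$ is spanned by those $e_x$ for which $\sigma$ lies in some $H_i(x)$. This gives an isomorphism of chain complexes
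\begin{equation}\label{eq:split}
\cB\cong\bigoplus_{x\in E}\Bigl(D_*(\fn)\Big/\sum_iD_*(H_i(x))\Bigr).
\end{equation}
The isomorphism has norm at most $|E|$, and its inverse has norm at most $2^m$.

Fix $x$, write $H_i=H_i(x)$, and discard the indices for which $H_i$ is empty. The union of the full simplices on the sets $H_i$ and the subspace $H=\bigcup_iH_i$ of $\fn$ are both homotopy equivalent to the nerve of the $H_i$. So the $k$-th homology of the summand of \eqref{eq:split} indexed by $x$ is $\widetilde H_{k-1}(H)$. We claim that this vanishes. That is clear if $H$ is empty or equal to $\fn$. Otherwise, translate $H$ so that it misses the origin. It is then a radial deformation retract of the complement of the cone
$$Q=\{a\mid\chi_i(a)\le0\text{ for all remaining }i\}.$$
If $Q$ is not a linear subspace, choose $v\in Q$ with $-v\notin Q$; the complement of $Q$ is star-shaped about $-v$. If $Q$ is a subspace of codimension $j$, then by duality of cones the remaining $\chi_i$ positively span a $j$-dimensional subspace. Hence $j\ne k$, and $H\simeq S^{j-1}$. In both cases $\widetilde H_{k-1}(H)=0$.

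It remains to bound the fillings in this summand. For each set $J$ of indices such that $\bigcap_{i\in J}H_i$ is nonempty, choose a point $a_J$ of the intersection with $|a_J|\le CT$. This is possible because a minimal face of the intersection is an affine subspace cut out by some of the equations $\chi_i=\theta(x_i)$. Define $\rho(a)=a_{\{i\mid a\in H_i\}}$. Then $\rho$ maps each $H_i$ into itself, so $\rho$ and its prism operator act on the summand. A $k$-cycle $c$ in the summand is thus homologous to $\rho_*c$ by a chain of norm at most $(k+1)\|c\|$. We know that $c$ bounds. Applying $\rho$ to a filling shows that $\rho_*c$ bounds in the subcomplex spanned by tuples of the points $a_J$. There are at most $2^m$ such points, so this subcomplex has one of finitely many combinatorial types. For each type, the boundary map in degree $k+1$ has a linear section over its image. Hence $c$ bounds a chain of norm at most $C\|c\|$ which uses only points of $c$ and points $a_J$.

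Applying this to each component of $\phi(z)$ in \eqref{eq:split} gives a filling of $\phi(z)$ of norm at most $C|E|n$, as required.
\end{proof}

The next lemma shows that Theorem~\ref{thm:upper} covers every polycyclic group with an abelian normal subgroup and nilpotent quotient. It is a standard consequence of Robinson's vanishing theorem.

\begin{lemma}\label{lem:split}
An abelian-by-nilpotent polycyclic group $\Gamma$ is commensurable with a lattice in a group $\R^d\rtimes N$, where $N$ is simply connected and nilpotent. If $\Gamma=\Z^d\rtimes\Z^q$, one can take $N=\R^q$.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is torsion-free. A sufficiently late term $M$ of its lower central series is free abelian and has $M/[M,\Gamma]$ finite. The group $\Delta=\Gamma/M$ is nilpotent and $H_0(\Delta;M\otimes\Q)=0$, so $H^2(\Delta;M\otimes\Q)=0$ by \cite{Robinson}. The extension class therefore has some finite order $e$, and $\Gamma$ embeds with finite index in $(\frac1eM)\rtimes\Delta$. If $\Gamma=\Z^d\rtimes\Z^q$, we use the given splitting instead.

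The identity component of the real Zariski closure of the image of $\Delta$ in $GL_d(\R)$ is the direct product of a connected abelian group and a unipotent group. After passing to a finite-index subgroup, $\Delta$ is torsion-free, maps into this component, and has torsion-free image in the first factor. Both factors of the action then extend to the Malcev completion $N$ of $\Delta$.
\end{proof}

Combining this with Theorems~\ref{thm:lower} and \ref{thm:upper} gives the criterion in all dimensions.

\begin{cor}\label{cor:metabelian}
Let $\Gamma$ be an abelian-by-nilpotent polycyclic group, let $G=\R^d\rtimes N$ be as in Lemma~\ref{lem:split}, and let $k\ge1$. If $k$ is not critical for $(G,\R^d)$, then $\FV_\Gamma^{k+1}$ is polynomially bounded. If $k$ is critical, then
$$\exp(n^\epsilon)\preceq\FV_\Gamma^{k+1}(n)\preceq\exp(n^{1/k})$$
for some $\epsilon>0$, and $\FV_\Gamma^{k+1}(n)\sim\exp(n^{1/k})$ when $\Gamma=\Z^d\rtimes\Z^q$.
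\end{cor}

For an arbitrary polycyclic group, Theorem~\ref{thm:lower} detects the last bad dimension. To see this we use the following result, stated by Gromov and proved by Pallier \cite{Pallier}.

\begin{thm}\label{thm:nilpotent}
If $F$ is a finitely generated nilpotent group, then $\FV_F^{j+1}$ is polynomially bounded for every $j\ge1$.
\end{thm}

\begin{cor}\label{cor:last}
Let $\Gamma$ be polycyclic, and let $r$ be the least integer such that a finite-index subgroup of $\Gamma$ maps onto $\Z^r$ with nilpotent kernel. Then $\FV_\Gamma^{k+1}$ is polynomially bounded for all $k>r$. If $r\ge1$, then $\FV_\Gamma^{r+1}(n)\succeq\exp(n^\epsilon)$ for some $\epsilon>0$. In particular, quasi-isometric polycyclic groups have the same $r$.
\end{cor}
\begin{proof}
Passing to a finite-index subgroup does not change $r$. For the first assertion we may assume that $\Gamma$ is torsion-free and that $\Gamma/F=\Z^r$ with $F$ nilpotent. Let $X_F$ be the universal cover of a finite $K(F,1)$. By \cite[\S6.1]{Geo}, we can choose $X$ so that its cells are products of a cube of $\R^r$ and a cell of $X_F$. The boundary of such a cell is, up to sign, its boundary in $X_F$, plus terms over cubes of lower dimension.

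Let $z$ be a $k$-cycle with $k>r$, and let $p$ be the largest dimension of a cube that occurs in $z$. The part of $z$ over each $p$-cube is a cycle in $X_F$ of dimension $k-p\ge1$. Fill these cycles using Theorem~\ref{thm:nilpotent}, and subtract the boundary of the resulting chain from $z$. This lowers $p$ and increases the norm at most polynomially. After at most $r+1$ steps the cycle is zero.

For the second assertion, assume that $\Gamma$ is a lattice in $G$, and let $U$ be the nilradical of $G$. Then $G/U$ is abelian, $\Gamma\cap U$ is a lattice in $U$, and its image in $U/[U,U]$ is a lattice \cite[Ch.~II, III]{Rag}. So $\Gamma$ acts on $\fu/[\fu,\fu]$ by integer matrices of determinant $\pm1$. The sum of the weights, with multiplicity, therefore vanishes on $\Gamma$ and hence on $G$. It follows that the weights positively span their linear span $W$. Let $w=\dim W$, and let $h:G\to W^*$ be the evaluation map.

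There are finitely many monic integer polynomials of given degree with bounded roots, so $h(\Gamma)$ is discrete. It is also cocompact, so $h(\Gamma)\cong\Z^w$. By Kronecker's theorem, the eigenvalues of elements of $\Gamma\cap\ker h$ on $\fu/[\fu,\fu]$ are roots of unity of bounded order. A finite-index subgroup of $\Gamma\cap\ker h$ thus acts unipotently on $\fu/[\fu,\fu]$, hence on $\fu$, and so it is nilpotent. The quotient of $\Gamma$ by the Fitting subgroup of $\Gamma\cap\ker h$ is then virtually $\Z^w$. Hence $w\ge r\ge1$, and $w$ is critical. Theorem~\ref{thm:lower} gives $\FV_\Gamma^{w+1}(n)\succeq\exp(n^\epsilon)$, and the first assertion forces $w=r$.
\end{proof}

The Hirsch length is a quasi-isometry invariant of polycyclic groups \cite{BG}. By Corollary~\ref{cor:last}, so is the largest Hirsch length of a nilpotent normal subgroup of a finite-index subgroup. For lattices in nondegenerate split abelian-by-abelian groups, this also follows from the much finer rigidity results of Peng \cite{Peng}. Note that $r$ differs from the dimension of the asymptotic cone, computed by Cornulier \cite{Cor}. For a lattice in $\Sol_3\times\R$, that dimension is $2$, while $r=1$.

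Finally, there is no restriction on the pattern of bad dimensions.

\begin{cor}
For every finite set $S$ of positive integers, there is a group $\Gamma=\Z^d\rtimes\Z^q$ such that $\FV_\Gamma^{k+1}(n)\sim\exp(n^{1/k})$ for $k\in S$ and $\FV_\Gamma^{k+1}$ is polynomially bounded for all other $k\ge1$.
\end{cor}
\begin{proof}
We may assume that $S$ is nonempty. Let $q=\max S$, and let $W_s\subset(\R^q)^*$ be the span of the first $s$ coordinate functions. For each $s\in S$, let $\mathcal O_s$ be the ring of integers of a totally real field of degree $s+1$. By Dirichlet's theorem, its totally positive units form a group $\Z^s$. The logarithms of the embeddings give $s+1$ linear forms on this group with sum zero, any $s$ of which are independent. Let $\Z^q$ act on $\mathcal O_s$ through the projection to the first $s$ coordinates, followed by a nonsingular integer matrix $A_s$. Then
$$\Gamma=\Bigl(\bigoplus_{s\in S}\mathcal O_s\Bigr)\rtimes\Z^q$$
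is a lattice in a group $\R^d\rtimes\R^q$. The $s+1$ weights coming from $\mathcal O_s$, which we call the weights of level $s$, positively span $W_s$. So every $s\in S$ is critical.

Choose the $A_s$ in increasing order of $s$, subject to the following condition. Whenever $W'$ is spanned by weights of level less than $s$ and $J$ is a set of at most $s$ weights of level $s$,
$$\dim(W'+\spn J)=\min\{s,\dim W'+|J|\}.$$
These are finitely many nonempty Zariski-open conditions on $A_s$, so some integer matrix satisfies them all.

Suppose that a nonempty set of weights positively spans a subspace. It then satisfies a linear relation in which all coefficients are positive. Let $s$ be the highest level that occurs, let $J$ be the part of level $s$, and let $W'$ be the span of the rest. If $|J|=s+1$, the subspace is $W_s$. Otherwise the relation gives $\dim(W'+\spn J)<\dim W'+|J|$, and again the subspace is $W_s$. Thus $S$ is the set of critical dimensions, and Corollary~\ref{cor:metabelian} applies.
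\end{proof}

For example, $S=\{1,3\}$ gives a closed solvmanifold whose fundamental group has exponential $\FV^2$, polynomially bounded $\FV^3$, and $\FV^4(n)\sim\exp(n^{1/3})$.

When $U$ is not abelian, our results leave open the non-critical dimensions below $r$. Already for loops, the test in \cite{CT} involves the homology of $\fu$ as well as the weights, so the weights alone should not be expected to decide these cases. We have also not determined the degrees of the polynomial bounds, or the best $\epsilon$ in Theorem~\ref{thm:lower} when $U$ has no abelian complement.

\end{document}
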